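\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{rem}[theo]{\it Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\def\pp{\mathbb{P}}
\def\ee{\mathbb{E}}
\def\MM{\mathbb{M}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\dd{{\rm d}}
\def\ind{{\bf 1}}
\def\bp{{\bf p}}
\def\bn{{\bf n}}
\def\RR{{\cal R}}
\def\GG{{\cal G}}
\def\qed{\hfill\rule{6pt}{6pt}\bigskip}
\begin{document}
\title{On the exponent $2/3$\\ of one-dimensional self-repelling walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nearest neighbour walk $X$ on $\ZZ$ which is repelled by its own local time through a kernel $V$ of finite range. The `true' self-avoiding walk of Amit, Parisi and Peliti is a special case. If $V$ is positive semi-definite and decreases with distance, and if the walk starts from its stationary Gaussian environment, we show that $\ee|X_n|^p$ is of exact order $n^{2p/3}$ for every $p>0$, and that $\pp(|X_n|\ge an^{2/3})\le Ce^{-ca^3}$. In the stationary regime this confirms the exponent predicted in 1983, for a class of walks to which the Ray--Knight method does not apply. The proof reads the path in the direction of space. It rests on a martingale in an enlarged filtration and on an integration by parts formula for its drift.
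\end{abstract}

\noindent
{\large KEY WORDS}\hspace{0.4cm}
self-repelling walk, superdiffusivity, enlargement of filtration, local time

\section{Introduction}
A walk which prefers the places it has visited least should spread faster than a simple random walk, and the basic question is by how much. Amit, Parisi and Peliti \cite{APP} introduced the standard model, the `true' self-avoiding walk. It jumps to a neighbour $y$ with probability proportional to $\exp(-\beta L_n(y))$, where $L_n(y)$ counts the visits to $y$. In dimension one, its displacement after $n$ steps was predicted to be of order $n^{2/3}$, whatever the details of the repulsion. We refer to \cite{P} and the survey \cite{PP}.

The prediction has been proved for some special variants. T\'oth \cite{T} treated the walk which only compares the local times of the two adjacent edges, and T\'oth and Vet\H o \cite{TV} treated a similar walk in continuous time. The scaling limit, the true self-repelling motion, was constructed by T\'oth and Werner \cite{TW}, and functional convergence of T\'oth's walk was shown by Kosygina and Peterson \cite{KP}. All these limit theorems use the Ray--Knight method: the local time at a suitable stopping time is a Markov chain in the space variable.

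This structure is lost as soon as the walker feels more than the two adjacent edges, which already happens in the model of \cite{APP}. Erschler, T\'oth and Werner \cite{ETW} studied such walks, constructed stationary measures for some of them, and conjectured that these have the same scaling. Without the Ray--Knight method, the best estimates known to us are those of Tarr\`es, T\'oth and Valk\'o \cite{TTV} for the Brownian polymer, the diffusion analogue of these walks. Working in a stationary Gaussian environment, they placed the mean square displacement between $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms, the conjectured order being $t^{4/3}$. The diffusive behaviour predicted in dimension three and higher was also established in a stationary setting \cite{HTV}.

Our main result, Theorem \ref{main}, gives
$$c_p\,n^{2p/3}\,\le\,\ee|X_n|^p\,\le\,C_p\,n^{2p/3},\qquad n\ge1,\;p>0,$$
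for the stationary lattice walk with any decreasing, positive semi-definite repulsion of finite range. The original model of \cite{APP} is covered for every $\beta>0$. We do not treat the walk started from a flat environment, and we do not identify the scaling limit.

The plan of the proof is taken from Assing and Bichard \cite{AB}. They read the stochastic heat equation as an evolution in space, and found that its solution is not adapted in this direction. Their remedy was to enlarge the filtration by boundary data, to compute the resulting drift by integration by parts, and to express this drift through the solution. We face the same obstacle, since the steps taken to the right of $x$ depend on what the walk did to the left of $x$. We therefore enlarge the spatial filtration by the history of the environment near $x$. The Gaussian integration by parts of \cite{AB} is replaced by the insertion of an excursion at the last visit to $x$.

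This produces a martingale in $x$ with bounded increments, so over a distance $R$ it fluctuates by $\sqrt R$. If the path is known to last only about $n$ steps, the martingale acquires a drift. The drift per site is essentially the probability that an excursion lasts longer than $n$, and stationarity suggests that this is at least of order $n^{-1/3}$. Comparing $Rn^{-1/3}$ with $\sqrt R$ leads to $R\lesssim n^{2/3}$.

The model is defined in Section \ref{notation}. Section \ref{results} states the results and explains how they fit together. Its steps are:
\begin{itemize}
\item find the stationary law and the bounds which it gives directly (Proposition \ref{stat}, Lemma \ref{apriori});
\item enlarge the spatial filtration, and find a martingale and its drift (Proposition \ref{mart});
\item bound the drift by a functional of a Gaussian field (Lemma \ref{drift});
\item compare drift and fluctuation, first in mean and then on rare events (Propositions \ref{tight} and \ref{expo}, Theorem \ref{main}).
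\end{itemize}
All proofs are collected in Section \ref{proofs}.

\section{Notation}\label{notation}
Throughout, $V:\ZZ\to[0,\infty)$ is even, positive semi-definite and non-increasing on $\{0,1,2,\dots\}$. We assume that $V(0)>0$ and that $V(x)=0$ for $|x|\ge r$, where $r\ge1$ is an integer. Put $V_y=V(\cdot-y)$ and $\bar V=\sum_xV(x)$. Positive constants $c,C$ depend only on $V$ and $r$, and may change from line to line. Intervals of sites are subsets of $\ZZ$.

A {\it field} is a function $g:\ZZ\to\mathbb R$, thought of as the slope of a landscape. The walk is the Markov chain $(X_n,g_n)$ defined by the following two rules:
\begin{itemize}
\item the next step goes to the right with probability $(1+e^{g_n(X_n)})^{-1}$, and to the left otherwise;
\item crossing the edge $\{y,y+1\}$, in either direction, adds $V_y-V_{y+1}$ to the field.
\end{itemize}

A {\it path} $\gamma=(\gamma_0,\dots,\gamma_{|\gamma|})$ is finite and has nearest neighbour steps, and $\bar\gamma$ is its reversal. We write $P_g(\gamma)$ for the probability that the walk started from $(\gamma_0,g)$ begins with $\gamma$, and $g_\gamma$ for the field at the end of $\gamma$. Let $\ell_\gamma(y)$ be the number of crossings of $\{y,y+1\}$ and put $H_\gamma=V\ast\ell_\gamma$. Then
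\begin{equation}\label{H}
g_\gamma(x)=g(x)+H_\gamma(x)-H_\gamma(x-1),\qquad
H_\gamma\ge V(0)\ell_\gamma,\qquad
\sum_xH_\gamma(x)=\bar V|\gamma|.
\end{equation}
The assumptions on $V$ give:
\begin{itemize}
\item[(M)] A path in $(-\infty,x]$ does not increase the field on $[x,\infty)$ and does not change it on $[x+r,\infty)$. A path in $[x,\infty)$ does not decrease the field on $(-\infty,x]$ and does not change it on $(-\infty,x-r]$.
\end{itemize}
For an interval $I$ let $O_I(g)$ be the maximum of $|\sum_{x\in J}g(x)|$ over all intervals $J\subseteq I$. By (\ref{H}),
\begin{equation}\label{osc}
|H_\gamma(x)-H_\gamma(x')|\,\le\,O_I(g)+O_I(g_\gamma),\qquad x,x'\in I.
\end{equation}

Let $\mu$ be the law of the centred Gaussian field $G$ with covariance $2V(x-y)$. Let $\nu_y$ be the law of $G+\varepsilon V_y$, where $\varepsilon$ is an independent fair sign. The restrictions of $G$ to sets at distance at least $r$ are independent. Splitting sums into residue classes modulo $r$ and using the maximal inequality for Gaussian random walks, we obtain
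\begin{equation}\label{gauss}
\nu_y(O_I\ge u)\,\le\,Ce^{-cu^2/|I|},\qquad u\ge0,
\end{equation}
uniformly in $y$ and $I$.

Under $\pp$ the walk starts from $X_0=0$ and $g_0$ has law $\nu_0$. Norms $\|\cdot\|_p$ refer to $\pp$. The hitting time of $x$ is $T_x$, and
$$\RR_n=\max_{k\le n}X_k-\min_{k\le n}X_k,\qquad W=[-r,r],\qquad N_n=\#\{0\le k\le n:X_k\in W\}.$$
A site $x\ge1$ is called {\it tame} if $|g_{T_x}|\le1+V(0)$ on $[x,x+r)$.

A {\it left excursion from $x$} is a path $\omega$ of positive length from $x$ to $x$ which stays in $(-\infty,x)$ in between. For left excursions from $0$ put
$$\bp(\omega)=\int P_g(\omega)\,\nu_0(\dd g),\qquad
\bp^*(\omega)=\int_{\{|g|\le1+V(0)\ {\rm on}\ [0,r)\}}P_g(\omega)\,\nu_0(\dd g).$$
For $d\ge1$, let $\tau_d(\omega)$ be the first $k\ge1$ with $\omega_k\in\{0,-d\}$, and let $\pi(d)=\bp(\omega\mbox{ reaches }-d)$. Square brackets after a measure denote integration.

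\section{Results}\label{results}
We first relate the model to the walks of the introduction.

\begin{rem}\rm\label{examples}
\begin{itemize}
\item[(i)] The case $r=1$ is T\'oth's walk \cite{T} with exponential weights. For larger $r$ one obtains walks of the type studied in \cite{ETW}.
\item[(ii)] The model of \cite{APP} corresponds to $r=2$, $V(0)=\beta$ and $V(\pm1)=\beta/2$. Indeed, let the walk jump to a neighbour $y$ with probability proportional to $\exp(-\beta[h(y)+L_n(y)])$, where $h$ is an initial landscape. With $\ell$ the numbers of crossings up to time $n$,
$$2L_n(y)=\ell(y-1)+\ell(y)+\ind_{\{y=0\}}+\ind_{\{y=X_n\}}.$$
So this is our walk with $g_0(x)=\beta[\tilde h(x+1)-\tilde h(x-1)]$, where $\tilde h=h+\frac12\ind_{\{0\}}$. If $h$ has independent ${\cal N}(0,1/\beta)$ increments, then the law of $g_0$ is a Cameron--Martin shift of $\mu$.
\end{itemize}
\end{rem}

The first proposition is the lattice counterpart of the stationarity and the time reversal symmetry found in \cite{TTV}. Related Gibbs measures appear in \cite{ETW}. Introduce the $\sigma$-finite measure
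$$\MM(\dd g,\gamma)\,=\,\nu_{\gamma_0}(\dd g)\,P_g(\gamma)$$
on pairs of a field and a path. Call $g$ {\it recurrent} if, from every starting point, the walk with initial field $g$ almost surely visits every site infinitely often.

\begin{prop}\label{stat}
\begin{itemize}
\item[(i)] The map $(g,\gamma)\mapsto(-g_\gamma,\bar\gamma)$ preserves $\MM$.
\item[(ii)] Under $\pp$ the chain $\eta_n=g_n(X_n+\cdot)$ is stationary and ergodic. The process $X$ has stationary increments and the same law as $-X$.
\item[(iii)] Each $\nu_y$ is equivalent to $\mu$, and $\mu$-almost every field is recurrent.
\end{itemize}
\end{prop}

By (\ref{H}), the smoothed local time is thus a difference of two landscapes which both look like random walks. This stops it from piling up in a small region.

\begin{lemma}\label{apriori}
For all $n,u\ge1$:
\begin{itemize}
\item[(i)] $\pp(\RR_n\le u)\le C\exp(-cn^2/u^3)$;
\item[(ii)] $\pp(N_n\ge u)\le C\exp(-cu^3/n)$;
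\item[(iii)] $\pp([2r,u]\mbox{ contains fewer than }cu\mbox{ tame sites})\le Ce^{-cu}$.
\end{itemize}
\end{lemma}

Item (i) already says that the range is at least of order $n^{2/3}$. The upper bound is harder. Both landscapes could have the right law and yet be almost equal, so that the walk travels far while leaving little local time behind. To exclude this we turn to the direction of space.

Fix a recurrent field $g$, sites $y<z$ and an integer $\kappa\ge1$. Let $\Gamma(y,z,\kappa)$ be the set of paths from $y$ which end at their $\kappa$th visit to $z$. Then $P_g$ is a probability on this set, and we denote its expectation by $E$. We explore $\gamma$ from right to left. The natural information at $x$ is the sequence of positions of $\gamma$ in $[x,\infty)$. If $r=1$, it determines the probabilities of the steps taken there. In general it does not, because a left excursion from $x$ changes the field on $[x,x+r)$ by an unseen amount.

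So we add these boundary data. Let $g_k$ be the field after $k$ steps of $\gamma$. List the pairs
$$\bigl(\gamma_k\,,\;g_k|_{[x,\infty)}\bigr)\qquad\mbox{for those $k$ with $\gamma_k\ge x$}$$
in chronological order, without recording the times $k$. Let $\GG_x$ be the $\sigma$-algebra generated by this list. Then $\GG_{x+1}\subseteq\GG_x$.

For $y\le x<z$ let $\sigma$ be the time of the last visit to $x$. Call $x$ {\it clean} if, from time $\sigma$, the path makes $r$ steps to the right and then stays in $[x+r,\infty)$. Let $J_x$ be the event that there is a last but one visit to $x$, at time $\sigma'$ say, and that $\gamma_{\sigma'+1}=x-1$. Put
$$w_x(g)\,=\,P_g((x,x+1,\dots,x+r))\,=\,\prod_{i=0}^{r-1}\bigl(1+e^{g(x+i)+V(i)-V(0)}\bigr)^{-1}$$
and define
\begin{equation}\label{xi}
\xi_x\,=\,\ind_{\{x\ {\rm clean}\}}\left(\frac1{1+e^{-g_\sigma(x)}}-\ind_{J_x}\frac{w_x(g_{\sigma'})}{w_x(g_\sigma)}\right).
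\end{equation}
Given $f:\ZZ\to[0,\infty)$, put $F(\gamma)=\exp(-\sum_{k=1}^{|\gamma|}f(\gamma_k))$ and
\begin{equation}\label{rho}
\varrho_x\,=\,\ind_{\{x\ {\rm clean}\}}\sum_\omega P_{g_\gamma-V_x}(\omega)\,(1-F(\omega))\,\ge\,0,
\end{equation}
where the sum is over the left excursions from $x$.

\begin{prop}\label{mart}
Let $y\le x<z$.
\begin{itemize}
\item[(i)] The variable $\xi_x$ is $\GG_x$-measurable, $|\xi_x|\le1$ and $E[\xi_x|\GG_{x+r}]=0$. For every interval $I\subseteq[y,z)$ and $u>0$,
$$P_g\Bigl(\,\sum_{x\in I}\xi_x>u\Bigr)\,\le\,Ce^{-cu^2/|I|}.$$
\item[(ii)] $E[F\xi_x|\GG_{x+r}]=E[F\varrho_x|\GG_{x+r}]$.
\end{itemize}
\end{prop}

\begin{rem}\rm
Weighting by $F$ means conditioning the walk to survive killing at rate $f$. Item (ii) identifies the drift created by this extra information, and it plays the part of the drift formula of \cite{AB}. Its proof is an insertion identity in the spirit of Mecke's formula for Poisson processes. Inserting at the {\it last} visit is essential, because the rest of the path then feels the new excursion for only $r$ steps.
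\end{rem}

Apart from the indicator, the drift depends only on the final field, whose law is known from Proposition \ref{stat}. To make use of this, let $G$ have law $\mu$ and let $U_y$, $y\in\ZZ$, be independent uniform variables on the unit interval, independent of $G$. Put
$$B_x=\{U_y\le(1+e^{G(y)})^{-1}\mbox{ for }x<y<x+r\},\qquad
\bn(\omega)=\ee\bigl[\ind_{B_0}P_{G-V_0}(\omega)\bigr],$$
where $\omega$ is a left excursion from $0$.

\begin{lemma}\label{drift}
\begin{itemize}
\item[(i)] A walk $\bar X$ started from $z$, with initial field $\bar g$ of law $\nu_z$, can be coupled with $(G,U)$ so that the following holds. If $\bar\gamma$ is an initial piece of $\bar X$ and $g_\gamma=-\bar g$, then
$$\varrho_x\,\ge\,\ind_{B_x}\sum_\omega P_{G-V_x}(\omega)(1-F(\omega)),\qquad\gamma_0\le x\le z-2r.$$
\item[(ii)] $c\,\bp^*\le\bn\le2\bp$.
\item[(iii)] Let $N^x(\omega)$ be the number of visits of $\omega$ to $W-x$. For integers $x>r$ and $m\ge1$,
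$$\bn[m\wedge N^x]\,\ge\,c\,\pp(N_{T_x}\le m,\;x\mbox{ tame}).$$
\item[(iv)] $\bn[\tau_d]\le2d$ for all $d\ge1$. There is $L_0\ge2r$ such that $\bn[\tau_L\wedge L^{3/2}]\ge cL$ for all integers $L\ge L_0$.
\end{itemize}
\end{lemma}

We apply the drift formula twice. The first time we kill the walk only in $W$. The final field is then exactly stationary under the weighted law, so the mean of the drift is all we need.

\begin{prop}\label{tight}
$\pp(\max_{k\le n}X_k\ge an^{2/3})\le Ca^{-2/5}$ for all $n\ge1$ and $a>0$.
\end{prop}

This proves tightness, but the tail is too heavy to give moments. The second time we kill at a constant rate. The drift must now be large on an event of small probability. This requires a second moment estimate, which involves $\pi$.

\begin{prop}\label{expo}
Let $0<\lambda\le1$ and $K\ge1$. Assume that $\pi(d)\le Kd^{-1/2}$ for $1\le d\le\lambda^{-2/3}$. Then, for all $a\ge1$,
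$$\lambda\sum_{n\ge1}e^{-\lambda n}\,\pp(a\le\lambda^{2/3}X_n<2a)\,\le\,Ca^2\exp(-caK^{-2/3}).$$
\end{prop}

In turn, $K$ can be bounded in terms of the second moments of $X$. The two propositions together close this circle.

\begin{theo}\label{main}
For every $p>0$ there are $0<c_p\le C_p<\infty$ such that
\begin{equation}\label{moments}
c_p\,n^{2p/3}\,\le\,\ee|X_n|^p\,\le\,C_p\,n^{2p/3},\qquad n\ge1.
\end{equation}
Moreover, for all $n,a\ge1$,
\begin{equation}\label{tails}
\pp\Bigl(a^{-1}n^{2/3}\le\max_{k\le n}|X_k|\le an^{2/3}\Bigr)\,\ge\,1-Ce^{-ca^3}.
\end{equation}
\end{theo}

The cubic exponent in the upper tail agrees with the one found by Dumaz \cite{D} for the true self-repelling motion.

\begin{cor}\label{cor}
\begin{itemize}
\item[(i)] The theorem remains true, with other constants, if $g_0$ has law $\mu$ or a Cameron--Martin shift of $\mu$. In particular it holds for the `true' self-avoiding walk of \cite{APP}, for every $\beta>0$, when the initial landscape has independent ${\cal N}(0,1/\beta)$ increments.
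\item[(ii)] For $\mu$-almost every initial field, almost surely for all large $n$,
$$c\,n^{2/3}(\log\log n)^{-1/3}\,\le\,\max_{k\le n}|X_k|\,\le\,C\,n^{2/3}(\log\log n)^{1/3}.$$
\item[(iii)] $c\,n^{-1/3}\le\pp(X_k\ne0\mbox{ for }1\le k\le n)\le C\,n^{-1/3}$ for all $n\ge1$.
\end{itemize}
\end{cor}

\section{Proofs}\label{proofs}
{\it Proof} of {\bf Proposition \ref{stat}}.
By the Cameron--Martin formula, the law of $G\pm V_x$ has density $\exp(\pm g(x)/2-V(0)/4)$ with respect to $\mu$. Hence $\nu_x$ has density $e^{-V(0)/4}\cosh(g(x)/2)$, and
\begin{equation}\label{onestep}
\nu_x(\dd g)\,P_g((x,x\pm1))\,=\,\tfrac12\,{\rm Law}(G\mp V_x)(\dd g).
\end{equation}
The step from $x$ to $x\pm1$ turns $G\mp V_x$ into $G\mp V_{x\pm1}$. Summing over the two steps shows that $\eta_1$ has law $\nu_0$, which gives stationarity. The symmetry in (ii) comes from replacing $g$ by $-g(-\,\cdot)$.

Changing the sign of the field exchanges the probabilities of the two steps. So (\ref{onestep}), used at $x\pm1$, shows that for a path of one step the map $g\mapsto g_\gamma$ carries
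$$\nu_{\gamma_0}(\dd g)P_g(\gamma)\qquad\mbox{into}\qquad\nu_{\gamma_{|\gamma|}}(\dd g)P_{-g}(\bar\gamma).$$
Since $(-g_\gamma)_{\bar\gamma}=-g$, this extends to all paths by induction on the length. As $\nu_x$ is invariant under a change of sign, (i) follows.

For ergodicity, let $\phi$ be bounded and measurable with $\phi(\eta_1)=\phi(\eta_0)$ a.s. Given $X_1=1$, the pair $(\eta_0,\eta_1)$ has the law of $(G-V_0,G(1+\cdot)-V_0)$. So $\phi(G-V_0)$ is shift invariant, hence constant. The law of $G-V_0$ is equivalent to $\nu_0$, so $\phi$ is constant $\nu_0$-a.s.

The process $X_n+\sum_{k<n}\tanh(\eta_k(0)/2)$ is a martingale with bounded increments, and the summands have mean zero. So $X_n/n\to0$ a.s.\ by the ergodic theorem, and $\ee\RR_n=o(n)$. We now use the classical relation between range and return \cite{S}. The walk is at different sites at those times $k<n$ after which it never returns to $X_k$. Therefore
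$$n\,\pp(X_k\ne0\mbox{ for all }k\ge1)\,\le\,\ee\RR_n+1,$$
and the probability on the left is zero. By stationarity, every visited site is visited infinitely often. As long as $x+1>0$ has not been visited, (M) shows that each visit to $x$ is followed by a step to the right with probability at least $(1+e^{g_0(x)})^{-1}$. So all positive sites are visited, and by symmetry so are all negative ones. Since $\mu$ is shift invariant and equivalent to $\nu_0$, this proves (iii).\qed

{\it Proof} of {\bf Lemma \ref{apriori}}.
We may take $u$ to be an integer. If $\RR_n\le u$, then the path $\gamma$ of the first $n$ steps uses at most $u$ edges. So $H_\gamma(y)\ge V(0)n/u$ for some $|y|\le u$, whereas $H_\gamma(u+r)=0$. With $I=[-2u,2u+r]$, (\ref{osc}) gives $O_I(g_0)+O_I(\eta_n)\ge V(0)n/u$. Now (i) follows from stationarity and (\ref{gauss}).

For (ii) we may assume $2\le u\le n+1$. Let $\gamma$ be the walk stopped at its $u$th visit to $W$, time $0$ included. The set of paths from $W$ to $W$ with exactly $u$ visits to $W$ is invariant under reversal. By Proposition \ref{stat}(i), the law of $g_\gamma$ is therefore bounded by $\sum_{y\in W}\nu_y$.

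The $u-1$ steps which end in $W$ use at most $2r+2$ edges, so $H_\gamma(y)\ge c_0u$ for some $y\in[-r-1,r]$ and a constant $c_0>0$. Put $L=\lceil2\bar Vn/(c_0u)\rceil$. If $|\gamma|\le n$, then by (\ref{H}) there is $y'\in[1,L]$ with $H_\gamma(y')\le c_0u/2$. Thus $O_I(g_0)+O_I(g_\gamma)\ge c_0u/2$ for $I=[-r-1,L+r]$. As $|I|\le Cn/u$, (ii) follows from (\ref{gauss}).

For (iii) write $g_0=G+\varepsilon V_0$. Construct the walk so that its first departure from $y$ is to the right if and only if $U_y$ is at most the current probability of that step. Let $x\ge2r$, and suppose that
$$|G|\le1\mbox{ on }[x-r,x+r)\qquad\mbox{and}\qquad U_y\le(1+e)^{-1}\mbox{ for }x-r\le y<x.$$
By (M), the field at $y\ge0$ at time $T_y$ is at most $g_0(y)$. So the walk goes straight to $x$ from time $T_{x-r}$. Using (M) again, $g_{T_x}=G-V_x$ on $[x,x+r)$, so $x$ is tame. For $x=3r,6r,9r,\dots$ the displayed events are independent and have the same positive probability. The Chernoff bound gives (iii).\qed

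{\it Proof} of {\bf Proposition \ref{mart}}.
The list which generates $\GG_x$ shows whether $x$ is clean. The event $J_x$ occurs exactly when the list has at least two entries with position $x$ and the last two of them are adjacent. These entries contain $g_{\sigma'}$ and $g_\sigma$ on $[x,\infty)$. So $\xi_x$ is $\GG_x$-measurable.

Write (\ref{xi}) as $\xi_x=q_x-D_x$, both terms including the indicator that $x$ is clean. On $J_x$, (M) gives $g_\sigma\le g_{\sigma'}$ on $[x,\infty)$. Hence $0\le D_x\le1$ and $|\xi_x|\le1$.

Let $x$ be clean for $\gamma\in\Gamma(y,z,\kappa)$ and let $\omega$ be a left excursion from $x$. Denote by $\gamma\oplus\omega$ the path obtained by inserting $\omega$ at time $\sigma$. The map $(\gamma,\omega)\mapsto\gamma\oplus\omega$ is a bijection onto the set of paths in $\Gamma(y,z,\kappa)$ for which $x$ is clean and $J_x$ occurs.

The $r$ steps of $\gamma$ after time $\sigma$ add $V_x-V_{x+r}$ to the field, and the later ones do not change it on $(-\infty,x]$. So $g_\sigma=g_\gamma-V_x$ on $(-\infty,x]$, which gives $P_{g_\sigma}(\omega)=P_{g_\gamma-V_x}(\omega)$. By (M), inserting $\omega$ changes the probabilities of these $r$ steps and of no other step of $\gamma$. The factor $D_x$ undoes this change, that is,
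$$P_g(\gamma\oplus\omega)\,D_x(\gamma\oplus\omega)\,=\,P_g(\gamma)\,P_{g_\gamma-V_x}(\omega).$$
Summing over $\gamma$ and $\omega$, we obtain the integration by parts formula
\begin{equation}\label{ibp}
E[D_x\Phi]\,=\,E\Bigl[\ind_{\{x\ {\rm clean}\}}\sum_\omega P_{g_\gamma-V_x}(\omega)\,\Phi(\gamma\oplus\omega)\Bigr]
\end{equation}
for every bounded function $\Phi$ of the path. Since $g$ is recurrent, an excursion once begun is completed almost surely, so
$$\ind_{\{x\ {\rm clean}\}}\sum_\omega P_{g_\gamma-V_x}(\omega)\,=\,q_x.$$

By (M), the insertion does not alter the list which generates $\GG_{x+r}$. Also $F(\gamma\oplus\omega)=F(\gamma)F(\omega)$. Taking $\Phi=F\Phi'$ in (\ref{ibp}), with $\Phi'$ bounded and $\GG_{x+r}$-measurable, proves (ii). The case $f=0$ gives $E[\xi_x|\GG_{x+r}]=0$. Thus, along each residue class modulo $r$, the $\xi_x$ read from right to left are martingale differences bounded by one. Azuma's inequality, applied to each class, bounds the probability in (i) by $r\exp(-u^2/(2r^2|I|))$.\qed

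{\it Proof} of {\bf Lemma \ref{drift}}.
For (i) take $\bar g=-G-\varepsilon V_z$, so that $g_\gamma=G$ on $(-\infty,z-r]$. Let the first departure of $\bar X$ from $y$ be to the left if and only if $U_y$ is at most the current probability of that step. For $y\le z-r$ this probability is at least $(1+e^{G(y)})^{-1}$, by (M). So on $B_x$ the walk $\bar X$ goes straight to $x$ after first reaching $x+r-1$. This says that $x$ is clean for $\gamma$, and (i) follows from (\ref{rho}).

By (\ref{onestep}),
$$\bn(\omega)\,=\int\frac2{1+e^{g(0)}}\prod_{0<y<r}\frac1{1+e^{g(y)+V(y)}}\;P_g(\omega)\,\nu_0(\dd g),$$
which proves (ii).

For the remaining items, let $\omega$ be a left excursion from $0$ with $\omega_k=-x<0$. The path $\omega^{(k)}=(x+\omega_k,\dots,x+\omega_0)$ starts at $0$ and ends when it first hits $x$, and every such path arises in this way. So Proposition \ref{stat} and shift invariance give, for $\Phi\ge0$ and $x\ge1$,
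\begin{equation}\label{rev}
\bp^*\Bigl[\sum_{k:\,\omega_k=-x}\Phi(\omega^{(k)})\Bigr]\,=\,\ee\bigl[\Phi(X_0,\dots,X_{T_x});\;x\mbox{ tame}\bigr].
\end{equation}
The same identity holds for $\bp$ if the condition that $x$ is tame is dropped.

At most $m\wedge N^x(\omega)$ of the paths $\omega^{(k)}$ with $\omega_k=-x$ have at most $m$ visits to $W$. Together with (ii) and (\ref{rev}), this proves (iii).

Next, a time $0<k<|\omega|$ satisfies $k<\tau_d$ exactly when the range of $\omega^{(k)}$ is less than $d$. Summing (\ref{rev}) for $\bp$ over $x$ gives
\begin{equation}\label{kac}
\bp[\tau_d]\,=\,\tfrac12+\sum_{x\ge1}\pp(\RR_{T_x}<d)\,\le\,d,
\end{equation}
and hence $\bn[\tau_d]\le2d$. In the same way,
$$\bp^*[\tau_L\wedge L^{3/2}]\,\ge\,\ee\,\#\{x\mbox{ tame}:T_x\le L^{3/2},\ \RR_{T_x}<L\}.$$
Let $L'=\lfloor\delta L\rfloor$ with $0<\delta<1/2$. If $\delta$ is a small constant and $L$ is large, Lemma \ref{apriori}(i) shows that the walk leaves $(-L',L')$ by time $L^{3/2}$ with probability at least $1/2$. By symmetry it does so at $L'$ with probability at least $1/4$, and then every tame $x\le L'$ is counted above. Lemma \ref{apriori}(iii) completes the proof of (iv).\qed

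{\it Proof} of {\bf Proposition \ref{tight}}.
We first show that, for integers $R\ge1$ and $1\le m\le\sqrt R$,
\begin{equation}\label{visits}
\pp(N_{T_R}\le m)\,\le\,C\,(m/\sqrt R)^{9/10}.
\end{equation}
We may assume that $R$ is large. Take $f=m^{-1}\ind_W$ in the definition of $F$, and put $Z=(1-e^{-1/m})^{-1}\ge m$. Let $\QQ$ be the restriction of $Z^{-1}F\,\MM$ to the paths from $W$ to $R$.

By Proposition \ref{stat}, $\QQ$ is a probability with the following description. The field $-g_\gamma$ has law $\nu_R$, and $\bar\gamma$ is the walk started from $(R,-g_\gamma)$ and stopped at its $(j+1)$th visit to $W$. Here $j$ is independent of this walk and of its initial field, with $\QQ(j\ge i)=e^{-i/m}$ for $i=0,1,2,\dots$

Put $M=\sum_{r<x\le R-2r}\xi_x$. We take expectations in Proposition \ref{mart}(ii), sum over the starting point and over $\kappa$, and integrate over $g$. Then Lemma \ref{drift}(i) and (iii) yield
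$$\QQ[M]\,=\sum_{r<x\le R-2r}\QQ[\varrho_x]\,\ge\sum_{r<x\le R-2r}\bn\bigl[1-e^{-N^x/m}\bigr]
\,\ge\,\frac cm\sum_{r<x\le R-2r}\pp(N_{T_x}\le m,\;x\mbox{ tame}).$$
Since $N_{T_x}\le N_{T_R}$, Lemma \ref{apriori}(iii) gives
\begin{equation}\label{Mlow}
\QQ[M]\,\ge\,\frac{cR}m\,\bigl(\pp(N_{T_R}\le m)-Ce^{-cR}\bigr).
\end{equation}

To bound $\QQ[M]$ from above, we control the number $\kappa$ of visits to $R$. We have $V(0)\kappa\le H_\gamma(R-1)+H_\gamma(R)$. Every step which contributes to $H_\gamma(0)$ ends in $W$, so $H_\gamma(0)\le V(0)j$. With $I=[0,R]$, (\ref{osc}) therefore gives
$$\kappa\,\le\,2j+C\,O_I(g_\gamma)+C\,O_I(g).$$
Recall that each $\Gamma(y,R,\kappa)$ has $P_g$-mass one and that $F\le1$. Let $u=v\sqrt R$ with $v\ge1$. By (\ref{gauss}),
$$\QQ(\kappa>u)\,\le\,\QQ(j>u/6)+\nu_R(O_I\ge cu)+\frac1Z\sum_{y\in W}\sum_{k>u}\nu_y(O_I\ge ck)\,\le\,\frac{C\sqrt R}m\,e^{-cv}.$$
By Proposition \ref{mart}(i), we also have $\QQ(M>u,\;\kappa\le u)\le CZ^{-1}u\,e^{-cv^2}$. Hence
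$$\QQ(M>v\sqrt R)\,\le\,\min\bigl\{1,\;C(\sqrt R/m)\,e^{-cv}\bigr\},$$
and integrating over $v$ gives $\QQ[M]\le C\sqrt R\,\log(2\sqrt R/m)$. Comparison with (\ref{Mlow}) proves (\ref{visits}).

Finally, we may assume $a\ge1$. Take $R=\lceil an^{2/3}\rceil$ and $m=\lfloor a^{1/18}n^{1/3}\rfloor$. By (\ref{visits}) and Lemma \ref{apriori}(ii),
$$\pp(T_R\le n)\,\le\,\pp(N_{T_R}\le m)+\pp(N_n\ge m)\,\le\,Ca^{-2/5}+Ce^{-ca^{1/6}},$$
which proves the proposition.\qed

{\it Proof} of {\bf Proposition \ref{expo}}.
Put $R=a\lambda^{-2/3}$ and $L=\lfloor K^{-1/3}\lambda^{-2/3}\rfloor$. Take $f\equiv\lambda$, so that $F(\gamma)=e^{-\lambda|\gamma|}$. Now let $\QQ$ be the restriction of $\lambda F\,\MM$ to the paths from $0$ whose endpoint $z$ lies in $[R,2R)$. We have to bound the total mass of $\QQ$, which is at most one. So we may assume $a\ge10K^{2/3}$.

We may also assume $L\ge L_0$. Indeed, otherwise $K^{-2/3}\le C\lambda^{1/3}$, and the claim follows because $|\gamma|\ge R$ bounds the mass by $Ce^{-\lambda R}=C\exp(-a\lambda^{1/3})$.

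Put $M=\sum_{0\le x<z}\xi_x$ and $S=\sum_{0\le x<z}\varrho_x$. We first show that, for a small constant $c_1>0$ and $\theta=c_1\lambda L$,
\begin{equation}\label{Slow}
\QQ(S<\theta R)\,\le\,\exp\bigl(-cR/(KL)\bigr).
\end{equation}
Let $t=L^{3/2}$ and
$$\psi_x\,=\,\ind_{B_x}\sum_\omega P_{G-V_x}(\omega)\,\bigl(\tau_L(\omega-x)\wedge t\bigr).$$
Since $\lambda t\le1$, we have $1-F(\omega)\ge\frac\lambda2(\tau_L(\omega-x)\wedge t)$. Fix the length $n$ of $\gamma$, reverse the path, and move its endpoint $z$ to the origin. By Proposition \ref{stat}(i) we obtain the first $n$ steps of a walk with law $\pp$, and on $\{z\ge R\}$ these steps visit all of $[-R,0]$. As $\lambda\sum_{n\ge1}e^{-\lambda n}\le1$, Lemma \ref{drift}(i) gives
\begin{equation}\label{Spsi}
\QQ(S<\theta R)\,\le\,\pp\Bigl(\sum_{-R\le x\le-2r}\psi_x<2c_1LR\Bigr).
\end{equation}

The sequence $(\psi_x)$ is stationary, $0\le\psi_x\le t$, and $\ee\psi_x\ge cL$ by Lemma \ref{drift}(iv). Because excursions are completed almost surely, $\psi_x$ depends only on $(G,U)$ restricted to $(x-L,x+r)$. Let $x=y+2r+d$ with $1\le d\le L$. Then
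$$\psi_x\,\le\,\sum_\omega P_{G-V_x}(\omega)\,\bigl(\tau_d(\omega-x)+t\,\ind_{\{\omega\ {\rm reaches}\ x-d\}}\bigr).$$
The right-hand side depends only on $G$ restricted to $(y+2r,x]$, so it is independent of $\psi_y$. By (\ref{onestep}) and (\ref{kac}), its mean is at most $2(d+t\pi(d))$. For $Y=\psi_1+\dots+\psi_L$ we obtain
$$\ee Y^2\,\le\,2\,\ee Y\,\Bigl((2r+1)t+2\sum_{d=1}^L\bigl(d+t\pi(d)\bigr)\Bigr)\,\le\,CKL^2\,\ee Y\,\le\,CK(\ee Y)^2,$$
where we used the assumption on $\pi$ and $\ee Y\ge cL^2$.

Since $R\ge10L$ and $L\ge2r$, the interval $[-R,-2r]$ contains $J\ge R/(8L)$ blocks of $L$ sites whose left ends are $4L$ apart. The sums of $\psi_x$ over these blocks are independent copies $Y_1,\dots,Y_J$ of $Y$. The inequality $\ee e^{-sY}\le\exp(-s\,\ee Y+s^2\ee Y^2/2)$, valid for $s\ge0$, yields
$$\pp\bigl(Y_1+\dots+Y_J\le\tfrac12J\,\ee Y\bigr)\,\le\,\exp\Bigl(-\frac{J(\ee Y)^2}{8\,\ee Y^2}\Bigr)\,\le\,\exp\bigl(-cR/(KL)\bigr).$$
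As $J\,\ee Y\ge cLR$, (\ref{Slow}) follows from (\ref{Spsi}) when $c_1$ is small.

Next let $\kappa$ be the number of visits of $\gamma$ to its endpoint, and put $\kappa_0=a\lambda^{-1/3}$. After reversal, these are visits to the starting point. Using Lemma \ref{apriori}(ii) and splitting the sum at $n=a/\lambda$, we get
\begin{equation}\label{kappa}
\QQ(\kappa>\kappa_0)\,\le\,C\lambda\sum_{n\ge1}e^{-\lambda n}e^{-c\kappa_0^3/n}\,\le\,Ce^{-ca}.
\end{equation}

The event $\Lambda=\{\kappa\le\kappa_0\}$ is a union of at most $2R\kappa_0$ sets $\Gamma(0,z,\kappa)$, and $\lambda R\kappa_0=a^2$. So Proposition \ref{mart} gives $\QQ[S\ind_\Lambda]=\QQ[M\ind_\Lambda]$ and
$$\QQ\bigl[(M-\theta R/2)^+\ind_\Lambda\bigr]\,\le\,Ca^2\int_{\theta R/2}^\infty e^{-cu^2/R}\,\dd u\,\le\,Ca^2\sqrt R\,e^{-c\theta^2R}.$$
Since $S\ge0$, it follows that
$$\theta R\,\bigl(\QQ(\Lambda)-\QQ(S<\theta R)\bigr)\,\le\,\QQ[M\ind_\Lambda]\,\le\,\tfrac12\theta R\,\QQ(\Lambda)+Ca^2\sqrt R\,e^{-c\theta^2R},$$
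that is,
$$\QQ(\Lambda)\,\le\,2\,\QQ(S<\theta R)+Ca^2(\theta^2R)^{-1/2}e^{-c\theta^2R}.$$
By the choice of $L$, both $R/(KL)$ and $\theta^2R$ are at least $caK^{-2/3}$, which is at least $c$. Together with (\ref{Slow}) and (\ref{kappa}), this proves the proposition.\qed

{\it Proof} of {\bf Theorem \ref{main}}.
We begin with two consequences of the stationarity of the increments, valid for $p\ge2$ with constants independent of $p$. If $s=2^J$, dyadic chaining gives
\begin{equation}\label{chain}
\|\RR_s\|_p\,\le\,2\sum_{j=0}^J2^{(J-j)/p}\|X_{2^j}\|_p\,\le\,Cs^{2/3}\max_{1\le k\le s}k^{-2/3}\|X_k\|_p.
\end{equation}
Averaging $|X_n|^p\le2^p(|X_k|^p+|X_n-X_k|^p)$ over $0\le k\le n$ gives, for $\lambda>0$,
\begin{equation}\label{fixed}
\ee|X_n|^p\,\le\,\frac{2^{p+1}e^{\lambda n}}{\lambda n}\;\lambda\sum_{k\ge1}e^{-\lambda k}\,\ee|X_k|^p.
\end{equation}

First we show that $n^{-2/3}\|X_n\|_2$ is bounded. Fix $n$ and put
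$$A\,=\,\max_{1\le k\le n}k^{-2/3}\|X_k\|_2\,\ge\,1.$$
We claim that
\begin{equation}\label{pi}
\pi(d)\,\le\,CA^{3/2}d^{-1/2},\qquad1\le d\le n^{2/3}.
\end{equation}
We may assume $d\ge2$. For $s=1,2,4,\dots$ let $\pi_s(d)$ be the probability that the walk reaches $-d$ before returning to $0$ and that $s<T_{-d}\le2s$. Consider the times $0\le k<s$ for which $X_{k+\cdot}-X_k$ has this property. If $k<k'$ are two of them, then $X_k-d<X_{k'}<X_k$. So there are at most $d$ such times, and there are none unless $\RR_{3s}\ge d$. Taking expectations,
$$s\,\pi_s(d)\,\le\,d\;\pp(\RR_{3s}\ge d).$$
Put $s_0=(d/A)^{3/2}\le n$. For $s\le s_0$ we bound the last probability by $CA^2s^{4/3}/d^2$, using $\|\RR_{3s}\|_2\le3\|\RR_s\|_2$ and (\ref{chain}). For $s>s_0$ we bound it by one. Summing over $s$ gives $\pi(d)\le CA^2s_0^{1/3}/d+2d/s_0$, which is (\ref{pi}).

To bound $A$, we may assume that the maximum defining it is attained at $k=n$. Take $\lambda=1/n$. We average Proposition \ref{tight} over time, and we apply Proposition \ref{expo} with $K=CA^{3/2}$. For $a\ge1$ this gives
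$$\lambda\sum_{k\ge1}e^{-\lambda k}\,\pp(a\le\lambda^{2/3}|X_k|<2a)\,\le\,C\min\{a^{-2/5},\;a^2e^{-ca/A}\}.$$
Multiply by $4a^2$ and sum over $a=1,2,4,\dots$ Use the first bound for $a\le C_1A\log(2A)$ and the second one otherwise, where $C_1$ is a large constant. By (\ref{fixed}),
$$A^2\,\le\,C\,\bigl(A\log(2A)\bigr)^{8/5}.$$
Hence $A\le C$, uniformly in $n$.

Second we prove the upper bounds. By (\ref{pi}), Proposition \ref{expo} now applies with a fixed $K$ for all $0<\lambda\le1$. Summing over $a=1,2,4,\dots$ gives
$$\lambda\sum_{k\ge1}e^{-\lambda k}\,\ee|X_k|^p\,\le\,(Cp)^p\lambda^{-2p/3},\qquad p\ge2.$$
For $p\le n$ we choose $\lambda=p/n$ in (\ref{fixed}) and obtain $\|X_n\|_p\le Cp^{1/3}n^{2/3}$. For $p>n$ this bound follows from $|X_n|\le n$. By (\ref{chain}),
$$\|\RR_n\|_p\,\le\,Cp^{1/3}n^{2/3},\qquad p\ge2,\;n\ge1.$$
This gives the upper bound in (\ref{moments}). Markov's inequality, with $p$ a small multiple of $a^3$, gives $\pp(\RR_n>an^{2/3})\le Ce^{-ca^3}$. Together with Lemma \ref{apriori}(i), this proves (\ref{tails}).

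It remains to bound $X_n$ itself from below. Let $u=\lceil C_2n^{2/3}\rceil$, where the constant $C_2$ is so large that $\pp(\RR_n+r>u)\le1/4$. Put
$$\phi(x)=(2u-|x-u|)^+,\qquad\Psi_y(g)=\sum_x\phi(x-y)\,g(x).$$
The function $\phi$ has slope one on $[-u,u]$ and slope at least $-1$ everywhere. By (\ref{H}) and summation by parts, $\Psi_{X_n}(g_n)-\Psi_{X_n}(g_0)$ equals $-\bar Vn$ when $\RR_n+r\le u$, and it never exceeds $\bar Vn$. So its mean is at most $-\bar Vn/2$. By stationarity, $\Psi_{X_n}(g_n)$ has the same mean as $\Psi_0(g_0)$. Therefore
$$\tfrac12\bar Vn\,\le\,\ee\,|\Psi_{X_n}(g_0)-\Psi_0(g_0)|.$$
Now $\Psi_{y+1}(g)-\Psi_y(g)$ is the difference of two sums of $g$ over subintervals of $[y-u,y+3u]$. Hence
$$|\Psi_{X_n}(g_0)-\Psi_0(g_0)|\,\le\,2|X_n|\,(|X_n|+3u)\,\zeta,\qquad
\zeta=\sup_{v\ge u}\frac{O_{[-v,v]}(g_0)}v.$$
Summing (\ref{gauss}) over dyadic values of $v/u$ shows that $\|\zeta\|_4\le Cu^{-1/2}$, and we know that $\|X_n\|_4\le Cu$. By H\"older's inequality, $n\le C\sqrt u\,\|X_n\|_2$, so $\|X_n\|_2\ge cn^{2/3}$. The Paley--Zygmund inequality and the bound on the fourth moment then give
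\begin{equation}\label{PZ}
\pp(|X_n|\ge cn^{2/3})\,\ge\,c,
\end{equation}
which implies the lower bound in (\ref{moments}) for every $p>0$.\qed

{\it Proof} of {\bf Corollary \ref{cor}}.
Let $\nu'$ be $\mu$ or a Cameron--Martin shift of $\mu$, and let $\pp'$ be the corresponding law of the walk. The explicit densities show that $\dd\nu'/\dd\nu_0\in L^2(\nu_0)$ and $\dd\nu_0/\dd\nu'\in L^2(\nu')$. So every event $\Lambda$ satisfies $\pp'(\Lambda)\le C'\pp(\Lambda)^{1/2}$ and $\pp(\Lambda)\le C'\pp'(\Lambda)^{1/2}$, with $C'$ depending on the shift. Thus (\ref{tails}) and (\ref{PZ}) carry over to $\pp'$, and they imply (\ref{moments}). With Remark \ref{examples}(ii), this proves (i).

Item (ii) follows from (\ref{tails}), the Borel--Cantelli lemma along $n=2^j$, and Fubini's theorem.

For (iii) let $u_n$ be the probability in question. By Proposition \ref{stat}(i), $u_k$ is the probability that $X_k$ is a new site. So $u_1+\dots+u_n=\ee\RR_n$, which lies between $cn^{2/3}$ and $Cn^{2/3}$. As $u_k$ is non-increasing, $nu_n\le Cn^{2/3}$. For a large integer constant $b$ we also have $bn\,u_n\ge\ee\RR_{bn}-\ee\RR_n\ge n^{2/3}$.\qed

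\end{document}
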